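\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,tikz,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sign}

\title{A Two-Player Stochastic Game without Markov Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A discounted stochastic game with finitely many states and actions has an equilibrium in which the players look only at the current state. For a continuum of states and transitions given by densities, Levy and McLennan found an eight-player game without a stationary equilibrium. Their example does not decide the case of two players, nor that of Markov strategies which may change with time.

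We answer both questions in the negative. We construct a game with two players, two actions each, and real-analytic payoffs and transition densities on the circle, which has no Nash equilibrium in Markov strategies for any discount factor and any initial state.

We describe the obstruction using the modulus of continuity with which Eder characterized compactness in the adapted weak topology. A Markov equilibrium exists exactly when there are approximate equilibria with a common modulus, and in our game every period of backward induction halves the scale on which the strategies oscillate. The construction also applies to long-run average payoffs and to Bayesian games. In the other direction we show that, for given transitions, generic continuous payoffs do admit a stationary equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

Two players watch a random point on a circle, and in every round each of them announces $+1$ or $-1$. Figure \ref{fig:rad} shows how they may play the first round of the game constructed below, if it is cut off after two, three or four rounds. They announce the same sign, which they read off from the position of the point. Every additional round doubles the frequency of the rule they use. The joint law of position and sign converges, to the measure on the right. In the limit the players still agree with each other, but no function of the position tells them what to agree on.

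\begin{figure}[ht]
\begin{tikzpicture}[x=2.3cm,y=.45cm]
\foreach \fr/\off/\hor in {1/0/2, 2/1.3/3, 4/2.6/4}{
  \draw[gray] (\off,0)--(\off+1,0);
  \foreach \idx in {1,...,\fr}{
    \draw[very thick] ({\off+(\idx-1)/\fr},1)--({\off+(\idx-0.5)/\fr},1);
    \draw[very thick] ({\off+(\idx-0.5)/\fr},-1)--({\off+\idx/\fr},-1);}
  \node at (\off+0.5,-2) {\small \hor\ rounds};}
\draw[gray] (3.9,0)--(4.9,0);
\draw[very thick,gray] (3.9,1)--(4.9,1);
\draw[very thick,gray] (3.9,-1)--(4.9,-1);
\node at (4.4,-2) {\small limit};
\end{tikzpicture}
\caption{Equilibrium play in the first round as a function of the state, and its weak limit, a fair coin.}
\label{fig:rad}
\end{figure}

This loss of compactness is the familiar obstacle to proving that stochastic games with a continuum of states have \emph{Markov} equilibria, in which play depends only on the date and the current state. With finitely many states there is even a stationary one \cite{Fink}. For transitions with densities, a number of substitutes are known. There are stationary approximate equilibria \cite{Nowak} and stationary equilibria with a public randomization device \cite{NR}. There are also subgame perfect equilibria which use the history \cite{MP}, and for atomless transitions it is enough to remember the previous period \cite{BD,JN}. Stationary equilibria proper exist under structural assumptions, such as additive payoffs and transitions \cite{HPRV}, state-independent transitions \cite{PS}, or a noise component in the state \cite{Duggan,HS}. See \cite{Survey} for a survey.

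On the negative side, Levy \cite{Levy} gave a game with deterministic transitions and no Markov equilibrium. Levy and McLennan \cite{LM}, correcting the second example of \cite{Levy}, gave a game with absolutely continuous transitions and no stationary equilibrium. This is the closest earlier work. Their game has eight players, and their theorem concerns stationary strategies. To the best of our knowledge two questions about absolutely continuous transitions have remained open. Does every two-player game have a stationary equilibrium? And does every game have a Markov equilibrium, if the strategies may depend on time? One example will answer both.

Let us fix the setting. A \emph{game} consists of a compact metric space $S$ with a Borel probability $m$, finite action sets $A_1,\dots,A_N$ with product $A$, continuous payoffs $u_i(s,a)$, and continuous probability densities $p(t\mid s,a)$ with respect to $m$. In period $n=0,1,\dots$ the players see the history, including the current state $s_n$, and simultaneously choose $a_n\in A$. The next state has law $p(\cdot\mid s_n,a_n)\,m$. Given a discount factor $\lambda\in(0,1)$, player $i$ maximizes $\E\sum_n\lambda^nu_i(s_n,a_n)$. We write $\Delta$ for the set of profiles of independent mixed actions, a compact subset of a Euclidean space.

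\begin{definition}
A \emph{Markov profile} is a sequence $\sigma=(\sigma_n)_{n\ge0}$ of Borel maps $S\to\Delta$. It is \emph{stationary} if $\sigma_n$ does not depend on $n$. It is a \emph{Markov perfect equilibrium} if it is a Nash equilibrium starting from every period and every state.
\end{definition}

\begin{theorem}\label{thm:main}
There is a game with two players and two actions for each, in which $S$ is the circle, $m$ is the uniform distribution, $u_1,u_2,p$ are real-analytic and $|p-1|\le 1/50$, with the following property. For every $\lambda\in(0,1)$ and every initial state, no Markov profile is a Nash equilibrium.

In particular the game has no Markov perfect equilibrium, stationary or not.
\end{theorem}

The example is as small as it can be. If only one player has a choice, then she faces a Markov decision problem and has a stationary optimal strategy \cite{Blackwell}.

We will use a notion from Eder's description of the compact sets in the adapted weak topology \cite{Eder}. He measures how far a joint law is from the graph of a function by coupling it with itself.

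\begin{definition}[Modulus of Continuity, \cite{Eder}]\label{def:moc}
Let $\Y$ be a compact metric space and let $\mu$ be a probability on $S\times\Y$. Writing $\rho$ for both metrics, set
\[
\omega_\mu(\delta):=\sup\Big\{\int\rho(y,y')\dd\gamma\ \Big|\ \gamma\text{ couples $\mu$ with $\mu$ and }\int\rho(s,s')\dd\gamma\le\delta\Big\}.
\]
For a Borel map $f:S\to\Y$ let $\mu_f$ be the law of $(s,f(s))$ under $m$, and write $\omega_f:=\omega_{\mu_f}$.
\end{definition}

Eder shows that $\mu$ is concentrated on a graph iff $\omega_\mu(\delta)\to0$ as $\delta\searrow0$, and that a common modulus plays the part of equicontinuity in an Arzel\`a--Ascoli theorem. For games this has the following consequence. Let $R_n(\sigma)$ be the largest amount that a single player can gain at state $s$ by deviating from $\sigma$ in period $n$ only, averaged over $s$ with respect to $m$.

\begin{theorem}\label{thm:crit}
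A game has a Markov perfect equilibrium iff there are Markov profiles $\sigma^k$ such that, for every $n$,
\begin{enumerate}
\item $\displaystyle\lim_{k\to\infty}R_n(\sigma^k)=0$ and
\item $\displaystyle\lim_{\delta\searrow0}\sup_k\omega_{\sigma^k_n}(\delta)=0$.
\end{enumerate}
The statement remains true if the equilibrium and the $\sigma^k$ are required to be stationary.
\end{theorem}

Condition (1) can always be met, by solving long finite games backwards. So a counterexample has to make the modulus deteriorate in each step of the backward induction, whichever equilibrium is selected. We do this with a smooth kernel that doubles frequencies. The first player reacts to the sign of a very small incentive and thereby restores the amplitude which the kernel has damped. The main difficulty is that she might become indifferent and randomize, which would stop the doubling. The second player is there to prevent this.

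Two ingredients have a history. Oscillating strategies which converge to a correlating device go back at least to Milgrom and Weber \cite{MW}. The use of further players to detect whether somebody randomizes is in the spirit of Harris, Reny and Robson \cite{HRR} and of \cite{LM}.

Although its data are analytic, the example is exceptional among continuous games.

\begin{theorem}\label{thm:generic}
Fix $S$, an atomless $m$, the action sets and $p$. In the Banach space of continuous payoffs $u$ there is a dense $G_\delta$ set on which the game has a stationary Markov perfect equilibrium for every $\lambda\in(0,1)$.
\end{theorem}

\section{The Modulus of Continuity of a Strategy}

\subsection{From measures to functions}

We need the results of \cite{Eder} only for the exponent $1$ and for measures with the fixed first marginal $m$. Eder also admits subprobabilities $\gamma$ in Definition \ref{def:moc}, which gives the same modulus by \cite[Lemma 2.4]{Eder}.

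\begin{proposition}[Eder]\label{prop:eder}
Let $\Y$ be a compact metric space.
\begin{enumerate}
\item\label{it:graph} Every Borel map $f:S\to\Y$ satisfies $\lim_{\delta\searrow0}\omega_f(\delta)=0$.
\item\label{it:aa} A set $F$ of such maps is relatively compact for the $L^1$-distance $\int\rho(f,f')\dd m$ iff $\lim_{\delta\searrow0}\sup_{f\in F}\omega_f(\delta)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first statement is \cite[Lemma 2.7]{Eder}. As $S\times\Y$ is compact, \cite[Theorem 2.10]{Eder} says that the condition in \ref{it:aa} holds iff $\{\mu_f\mid f\in F\}$ is relatively compact, for the Wasserstein distance $\mathcal W_1$, among the measures concentrated on a graph. Limits still have first marginal $m$. So it remains to see that $\mathcal W_1(\mu_{f_k},\mu_f)\to0$ iff $\int\rho(f,f_k)\dd m\to0$.

Consider the law of $(s,f(s),s,f_k(s))$. This coupling shows that $\mathcal W_1(\mu_{f_k},\mu_f)\le\int\rho(f,f_k)\dd m$. Conversely, by \cite[Lemma 4.2]{Eder}, if $\mu_{f_k}\to\mu_f$ and a sequence of couplings of these measures moves the $S$-coordinate by an average amount tending to $0$, then it does the same to the $\Y$-coordinate. Our couplings do not move the $S$-coordinate at all.
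\end{proof}

\subsection{Equilibria as limits}\label{sec:limits}

Let $d:=N|A|$. We regard $\R^d$, with the maximum norm, as the space of one-shot games, so that $u$ is a continuous map $S\to\R^d$. For $G\in\R^d$ and $y\in\Delta$ let $e(G,y)\in\R^N$ be the vector of expected payoffs, and let $r(G,y)\ge0$ be the largest gain from a unilateral deviation. Both $e$ and $r$ are locally Lipschitz.

The set $\{r=0\}$ is semialgebraic and, by Nash's theorem, projects onto $\R^d$. By definable choice and cell decomposition \cite[Chapters 3 and 6]{vdD}, there are a Borel map $\nu:\R^d\to\Delta$ and a closed Lebesgue null set $\Sigma\subseteq\R^d$ such that
\begin{equation}\label{eq:selection}
r(G,\nu(G))=0\text{ for all }G,\qquad \nu\text{ is continuous at every }G\notin\Sigma .
\end{equation}

For a bounded Borel map $v:S\to\R^N$ put
\[
Pv(s):=\Big(\int v_i(t)\,p(t\mid s,a)\dd m(t)\Big)_{i,a}\in\R^d .
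\]
Given a Markov profile $\sigma$, let $v_n(s)$ be the vector of payoffs from period $n$ on, discounted to period $n$, when $s_n=s$. Then
\[
v_n=e(G_n,\sigma_n)\quad\text{and}\quad R_n(\sigma)=\int r(G_n,\sigma_n)\dd m,\qquad\text{where }G_n:=u+\lambda Pv_{n+1}.
\]
By the one-shot deviation principle (see \cite{Blackwell}), $\sigma$ is a Markov perfect equilibrium iff $r(G_n(s),\sigma_n(s))=0$ for all $n$ and $s$.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
If $\sigma$ is a Markov perfect equilibrium, take $\sigma^k=\sigma$ and use Proposition \ref{prop:eder}\ref{it:graph}.

Conversely, let $\sigma^k$ satisfy (1) and (2). By Proposition \ref{prop:eder}\ref{it:aa} and a diagonal argument we may assume that $\sigma^k_n\to\sigma_n$ in $L^1(m)$ for every $n$. We mark the objects belonging to $\sigma^k$ by a superscript $k$.

Let $v_{n,h}$ be the part of $v_n$ collected in the first $h$ periods. Thus $v_{n,0}=0$ and $v_{n,h+1}=e(u+\lambda Pv_{n+1,h},\sigma_n)$. Since $p$ is bounded, $P$ turns convergence in $L^1(m)$ into uniform convergence. Induction on $h$ therefore gives $v^k_{n,h}\to v_{n,h}$ in $L^1(m)$. For every profile we have $\|v_{n,h}-v_n\|_\infty\le\lambda^h\|u\|_\infty/(1-\lambda)$. Hence $v^k_n\to v_n$ in $L^1(m)$ and $G^k_n\to G_n$ uniformly, so that $R_n(\sigma)=\lim_kR_n(\sigma^k)=0$.

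On the null set where $r(G_n,\sigma_n)>0$, replace $\sigma_n$ by $\nu(G_n)$. This changes none of the $G_n$, because $G_n$ depends only on the play in later periods, in which the state almost surely avoids null sets. The new profile is a Markov perfect equilibrium. If all $\sigma^k$ are stationary, then nothing in the construction depends on $n$.
\end{proof}

\subsection{An operator which doubles frequencies}

In this subsection and in Section \ref{sec:game}, $S$ is the circle $\T=\R/2\pi\mathbb Z$ with the arc-length metric, and $m$ is uniform. We set $\sgn0:=0$, and we call a Borel map $f:\T\to[-1,1]$ a \emph{sign function} if $|f|=1$ a.e.

\begin{lemma}\label{lem:osc}
If a sign function $f$ is odd and has period $L=2\pi/\ell$ for an integer $\ell\ge1$, then $\omega_f(L)=2$.
\end{lemma}

\begin{proof}
Let $\varphi$ reflect each arc $(jL,(j+1)L)$ in its midpoint, that is, $\varphi(s)=(2j+1)L-s$ on that arc. Then $\varphi$ preserves $m$ and moves points by at most $L$. Moreover $f(\varphi(s))=f(-s)=-f(s)$. So the law of $(s,f(s),\varphi(s),f(\varphi(s)))$ is admissible in Definition \ref{def:moc} and gives the value $2$, which is the diameter of $[-1,1]$.
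\end{proof}

Put $\eps:=1/200$, $g(t):=2+\cos t$ and
\begin{equation}\label{eq:q}
q(s,t):=\eps\sum_{k\ge1}2^{-k}\Big(\sin(2ks)\,\frac{\sin(kt)}{g(t)}+\sin\big((2k-1)s\big)\cos(kt)\Big).
\end{equation}
The series converges uniformly on a complex neighbourhood of $\T^2$, so $q$ is real-analytic. On $\T^2$ we have $|q|\le2\eps$. For bounded Borel $f$ let
\[
Qf(s):=\int q(s,t)f(t)\dd m(t).
\]

\begin{lemma}\label{lem:Q}
Let $f:\T\to\R$ be bounded and Borel.
\begin{enumerate}
\item\label{it:analytic} $Qf$ is odd and real-analytic, and $\|Qf\|_\infty\le2\eps\|f\|_\infty$. In particular, either $Qf\equiv0$ or $Qf$ has finitely many zeros.
\item\label{it:inj} $Qf\equiv0$ iff $f$ is a.e.\ constant.
\item\label{it:double} If $f$ is odd and has period $2\pi/\ell$, then $Q(gf)$ has period $\pi/\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
Qf(s)=\eps\sum_{k\ge1}2^{-k}\big(C_k(f)\sin(2ks)+D_k(f)\sin((2k-1)s)\big),
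\]
where $C_k(f)=\int (f/g)(t)\sin(kt)\dd m$ and $D_k(f)=\int f(t)\cos(kt)\dd m$. This gives \ref{it:analytic}.

The function $Qf$ vanishes iff all $C_k(f)$ and $D_k(f)$ do. The $C_k(f)$ vanish iff $f/g$ is even a.e., and since $g$ is even this means that $f$ is even a.e. The $D_k(f)$ vanish iff the even part of $f$ is a.e.\ constant. This proves \ref{it:inj}.

In \ref{it:double} the function $gf$ is odd, so $D_k(gf)=0$. Further, $C_k(gf)=\int f(t)\sin(kt)\dd m$ vanishes unless $\ell$ divides $k$. So only frequencies divisible by $2\ell$ occur in $Q(gf)$.
\end{proof}

The map which will describe one step of backward induction is
\[
Tf:=\sgn Q(gf).
\]

\begin{lemma}\label{lem:T}
If $f$ is a sign function and $j\ge1$, then $T^jf$ is a sign function and
\[
\omega_{T^jf}(2^{2-j}\pi)=2 .
\]
Consequently there is no sequence $(f_n)_{n\ge1}$ of sign functions with $f_n=Tf_{n+1}$ a.e.\ for all $n$.
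\end{lemma}

\begin{proof}
As $|gf|=g$ a.e., the function $gf$ is not a.e.\ constant. By Lemma \ref{lem:Q}\ref{it:analytic} and \ref{it:inj}, $Tf$ is an odd sign function. By Lemma \ref{lem:Q}\ref{it:double} and induction, $T^jf$ is an odd sign function with period $2\pi/2^{j-1}$. Now apply Lemma \ref{lem:osc}.

For a sequence as in the last statement we would have $f_1=T^jf_{j+1}$ a.e., and so $\omega_{f_1}(2^{2-j}\pi)=2$ for all $j$. This contradicts Proposition \ref{prop:eder}\ref{it:graph}.
\end{proof}

\section{Non-Existence of Markov Equilibria}\label{sec:game}

We can now write down the game. Player 1 chooses $a\in\{-1,1\}$ and player 2 chooses $b\in\{-1,1\}$. With $\eta(s):=\cos^2s$, let
\begin{equation}\label{eq:game}
\begin{gathered}
u_1(s,a,b):=g(s)\,b,\qquad u_2(s,a,b):=\eta(s)\,(ab-1),\\
p(t\mid s,a,b):=1+(a-b)\,q(s,t).
\end{gathered}
\end{equation}
These functions are real-analytic and $|p-1|\le4\eps=1/50$. Since $Q1=0$, each $p(\cdot\mid s,a,b)$ is a probability density. We identify a mixed action with its mean in $[-1,1]$.

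Player 1 has no influence on her current payoff, so she cares only about the next state. Player 2 wants to copy her. If he succeeds, the next state is uniform, and her action is recorded in her own payoff. Theorem \ref{thm:main} is contained in the following statement.

\begin{theorem}\label{thm:main2}
For every $\lambda\in(0,1)$ and every initial distribution, each Markov profile of the game \eqref{eq:game} allows one of the players to gain by changing strategy in a single period, to another function of the current state.
\end{theorem}

We reduce this to a statement about a system of equations, which we prove afterwards. The value $\lambda=1$ is included for use in Section \ref{sec:other}.

\begin{lemma}\label{lem:system}
Let $\lambda\in(0,1]$. There are no Borel functions $\alpha_n,\beta_n:\T\to[-1,1]$ and uniformly bounded Borel functions $x_n,z_n:\T\to\R$, $n\ge1$, such that, with
\[
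V_n:=g\beta_n+(\alpha_n-\beta_n)x_n,\qquad W_n:=\eta(\alpha_n\beta_n-1)+(\alpha_n-\beta_n)z_n,
\]
we have for all $n\ge1$
\begin{align}
x_n&=\lambda QV_{n+1}, & z_n&=\lambda QW_{n+1},\label{eq:rec}\\
\alpha_nx_n&=|x_n|\ \text{ a.e.}, & \beta_n(\eta\alpha_n-z_n)&=|\eta\alpha_n-z_n|\ \text{ a.e.}\label{eq:br}
\end{align}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $(\alpha_n,\beta_n)_{n\ge0}$ be a Markov profile. Write $v_n$ and $w_n$ for the payoffs of players 1 and 2 from period $n$ on. They are bounded by $3/(1-\lambda)$. Put $x_n:=\lambda Qv_{n+1}$ and $z_n:=\lambda Qw_{n+1}$.

Suppose that in period $n$ and state $s$ the players use the mixed actions $\alpha,\beta$, and that they follow the profile afterwards. Then they receive
\begin{align*}
&g(s)\beta+(\alpha-\beta)x_n(s)+\lambda\textstyle\int v_{n+1}\dd m\qquad\text{and}\\
&\eta(s)(\alpha\beta-1)+(\alpha-\beta)z_n(s)+\lambda\textstyle\int w_{n+1}\dd m .
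\end{align*}
In particular $v_n-V_n$ and $w_n-W_n$ are constant. As $Q$ annihilates constants, \eqref{eq:rec} holds.

By Lemma \ref{lem:system}, one of the identities \eqref{eq:br} fails on a set of positive measure for some $n\ge1$. If player 1 replaces $\alpha_n$ by $\sgn x_n$, she gains
\[
\lambda^n\,\E\big[(|x_n|-\alpha_nx_n)(s_n)\big].
\]
If player 2 replaces $\beta_n$ by $\sgn(\eta\alpha_n-z_n)$, he gains
\[
\lambda^n\,\E\big[\big(|\eta\alpha_n-z_n|-\beta_n(\eta\alpha_n-z_n)\big)(s_n)\big].
\]
Both integrands are nonnegative. The law of $s_n$ is not affected by the deviation and has density at least $49/50$. So one of the two gains is positive.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:system}]
Assume that there is a solution. By \eqref{eq:rec} and Lemma \ref{lem:Q}, the functions $x_n$ and $z_n$ are odd and real-analytic. Let $M:=\sup_n\|z_n\|_\infty<\infty$. From $|W_n|\le2+2M$ we get $M\le2\eps(2+2M)$, and therefore
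\begin{equation}\label{eq:M}
M\le5\eps .
\end{equation}
The second identity in \eqref{eq:br} gives
\begin{equation}\label{eq:W}
W_n=|\eta\alpha_n-z_n|-\eta+\alpha_nz_n\quad\text{a.e.}
\end{equation}

\emph{Step 1. If $x_n\not\equiv0$, then $V_n$ is not a.e.\ constant.}
In this case $x_n$ has finitely many zeros, so $\alpha_n=\sgn x_n$ a.e.\ and $\alpha_n$ is a sign function. On $I:=(-\pi/4,\pi/4)$ we have $\eta>1/2>M$. Hence $\eta\alpha_n-z_n$ has the sign of $\alpha_n$ a.e.\ on $I$, and \eqref{eq:br} gives $\beta_n=\alpha_n$ there. So $V_n=g\sgn x_n$ a.e.\ on $I$. This function is odd and a.e.\ different from $0$, so it is not constant.

\emph{Step 2. No $x_n$ vanishes identically.}
Suppose that $x_{n_0}\equiv0$. By Lemma \ref{lem:Q}\ref{it:inj}, $V_{n_0+1}$ is a.e.\ constant, and by Step 1, $x_{n_0+1}\equiv0$. By induction, for every $n>n_0$ we have $x_n\equiv0$, and $V_n=g\beta_n$ is a.e.\ equal to a constant $c_n$.

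Let $n>n_0$. The function $g$ takes the value $|c_n|$ at most twice, so $|\beta_n|<1$ a.e. Thus player 2 randomizes, and \eqref{eq:br} forces $z_n=\eta\alpha_n$ a.e. This has two consequences. First, $|z_n|\le\eta$ a.e., hence everywhere by continuity, and so
\begin{equation}\label{eq:zero}
z_n(\pi/2)=0 .
\end{equation}
Second, \eqref{eq:W} becomes $W_n=-\eta+\alpha_nz_n$ a.e. Using this for $n+1$ in \eqref{eq:rec}, we find
\[
z_n=\lambda\big(-Q\eta+Q(\alpha_{n+1}z_{n+1})\big).
\]
Since $\eta(t)=\frac12+\frac12\cos2t$, formula \eqref{eq:q} gives $Q\eta(s)=\frac{\eps}{16}\sin3s$. By \eqref{eq:M} we have $\|Q(\alpha_{n+1}z_{n+1})\|_\infty\le10\eps^2$. Therefore
\[
z_n(\pi/2)\ge\lambda\eps\Big(\frac1{16}-10\eps\Big)=\lambda\eps\Big(\frac1{16}-\frac1{20}\Big)>0,
\]
which contradicts \eqref{eq:zero}.

\emph{Step 3. All $z_n$ vanish.}
By Step 2, $\alpha_n=\sgn x_n$ a.e., and $\alpha_n$ is a sign function for every $n$. So \eqref{eq:W} reads
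\[
W_n=|\eta-\alpha_nz_n|-(\eta-\alpha_nz_n)=2(\alpha_nz_n-\eta)^+\quad\text{a.e.}
\]
As $\eta\ge0$, we get $0\le W_n\le2M$ a.e. Then \eqref{eq:rec} yields $M\le4\eps M$, so $M=0$.

\emph{Step 4. Conclusion.}
Since $z_n\equiv0$ and $\eta>0$ a.e., \eqref{eq:br} gives $\beta_n=\alpha_n$ a.e. Hence $V_n=g\alpha_n$ a.e., and
\[
\alpha_n=\sgn Q(g\alpha_{n+1})=T\alpha_{n+1}\quad\text{a.e.}
\]
for all $n\ge1$. Lemma \ref{lem:T} says that this is impossible.
\end{proof}

\begin{remark}
The equilibria of Figure \ref{fig:rad} arise as follows. In a game of finite length, let both players use $T^j1$ when $j$ periods are left after the current one. Player 2 then always receives $0$, which is his maximum. The payoff of player 1 from that period on is $gT^j1$ plus a constant, so by the definition of $T$ she plays a best reply as well.

We have $Qg(s)=\frac\eps4\sin s$. For $f(t)=\sgn\sin(\ell t)$ and $\theta=2^{-\ell}$,
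\[
Q(gf)(s)=\frac{2\eps}\pi\sum_{k\text{ odd}}\frac{\theta^k}k\sin(2k\ell s)=\frac\eps\pi\arctan\frac{2\theta\sin(2\ell s)}{1-\theta^2}.
\]
Hence $T^j1(s)=\sgn\sin(2^{j-1}s)$ for $j\ge1$. In the weak limit both players follow a fair public coin. This is a stationary equilibrium with public randomization, in agreement with \cite{NR}.
\end{remark}

The game does have stationary approximate equilibria. If both players use $f_\ell(s)=\sgn\sin(\ell s)$, then $R_0\le2\|Q(gf_\ell)\|_\infty$, which tends to $0$. But no family of increasingly accurate ones can be kept regular.

\begin{corollary}
Fix $\lambda\in(0,1)$ and a function $\varpi$ with $\lim_{\delta\searrow0}\varpi(\delta)=0$. There is $\theta>0$ such that no stationary profile $\sigma$ of the game \eqref{eq:game} satisfies both $R_0(\sigma)\le\theta$ and $\omega_{\sigma_0}\le\varpi$.
\end{corollary}

\begin{proof}
Otherwise Theorem \ref{thm:crit} would provide a stationary Markov perfect equilibrium, contrary to Theorem \ref{thm:main2}.
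\end{proof}

\section{Further Applications}\label{sec:other}

\subsection{Long-run average payoffs}

The densities in \eqref{eq:game} are bounded below, so the game is uniformly ergodic. This does not help when the players are infinitely patient.

\begin{theorem}
In the game \eqref{eq:game} with the payoffs $\liminf_{H}\frac1H\E\sum_{n<H}u_i(s_n,a_n,b_n)$, no stationary profile is a Nash equilibrium, whatever the initial state.
\end{theorem}

\begin{proof}
Under any stationary profile the state is a Markov chain whose transition density is at least $49/50$. By Doeblin's theorem its law converges in total variation, geometrically and uniformly in the initial state, to an invariant law, and that law has density at least $49/50$. The payoffs $\bar u_1,\bar u_2$ are the means under the invariant law.

Suppose that $(\alpha,\beta)$ is an equilibrium. The function $v(s):=\sum_{n\ge0}\big(\E_s[u_1(s_n,a_n,b_n)]-\bar u_1\big)$ is bounded. With $x:=Qv$ it satisfies
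\[
v+\bar u_1=g\beta+(\alpha-\beta)x+\textstyle\int v\dd m .
\]
Let player 1 switch to $\alpha'=\sgn x$. Write $\Pi'$ for the new transition operator and $m'$ for its invariant law. The last identity becomes $g\beta+\Pi'v-v=\bar u_1+|x|-\alpha x$. Integrating with respect to $m'$, we see that her new payoff is $\bar u_1+\int(|x|-\alpha x)\dd m'$. So $\alpha x=|x|$ a.e.

In the same way we define $w$ and $z:=Qw$ for player 2, and obtain $\beta(\eta\alpha-z)=|\eta\alpha-z|$ a.e. The constant sequence $(\alpha,\beta,x,z)$ now solves \eqref{eq:rec} and \eqref{eq:br} with $\lambda=1$, contrary to Lemma \ref{lem:system}.
\end{proof}

\subsection{Bayesian games}

A Bayesian game with finitely many actions and bounded continuous payoffs has an equilibrium if the joint law of the types is absolutely continuous with respect to the product of its marginals \cite{MW}. Simon \cite{Simon} and Hellman \cite{Hellman} gave games without measurable equilibria, using priors built from ergodic dynamics. Lemma \ref{lem:T} shows that a much milder failure of absolute continuity is enough: two players see the same signal.

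\begin{theorem}
Let $s$ and $t$ be independent and uniform on $\T$. Players 1 and 2 observe $s$, and player 3 observes $t$. They choose $a,b,c\in\{-1,1\}$ and receive, respectively,
\[
ac\,q(s,t)g(t),\qquad bc\,q(s,t)g(t),\qquad c\,\big(a\,q(t,s)g(s)+1-ab\big).
\]
This game has no Nash equilibrium in measurable behavioural strategies.
\end{theorem}

\begin{proof}
Let $\alpha(s),\beta(s),\gamma(t)$ be the mean actions in an equilibrium, and put
\[
x:=Q(g\gamma),\qquad \kappa:=\int(1-\alpha\beta)\dd m,\qquad y:=Q(g\alpha)+\kappa .
\]
The equilibrium conditions are $\alpha x=\beta x=|x|$ and $\gamma y=|y|$ a.e.

Suppose that $y\equiv0$. Since $Q(g\alpha)$ is odd, $\kappa=0$ and $Q(g\alpha)\equiv0$. The first identity makes $\alpha$ a sign function, and then the second contradicts Lemma \ref{lem:Q}\ref{it:inj}. So the analytic function $y$ has finitely many zeros, and $\gamma=\sgn y$ a.e.\ is a sign function. It follows that $x\not\equiv0$ and $\alpha=\beta=T\gamma$ a.e. Then $\kappa=0$, so $\gamma=T\alpha$ a.e. The sequence $\alpha,\gamma,\alpha,\gamma,\dots$ contradicts Lemma \ref{lem:T}.
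\end{proof}

\subsection{Generic payoffs}

We return to the general setting of Section \ref{sec:limits}. In the game \eqref{eq:game}, a continuation payoff of $0$ puts the one-shot game at a discontinuity of every equilibrium selection, at almost all states simultaneously. We show that for generic payoffs no continuation payoff can do this on a set of positive measure. Irregular payoff perturbations also occur in \cite{LM}, where they serve the opposite purpose.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $\nu$ and $\Sigma$ be as in \eqref{eq:selection}. For an integer $C\ge1$ put
\[
\K_C:=\{Pv\mid\|v\|_\infty\le C\}\subseteq C(S,\R^d).
\]
This set is convex and contains $0$. It is bounded and equicontinuous because $p$ is uniformly continuous, and it is closed by the weak$^*$ compactness of balls in $L^\infty(m)$. So it is compact.

For $f\in C(S,\R^d)$ let $\phi(f):=m\{s\mid f(s)\in\Sigma\}$. As $\Sigma$ is closed, $\phi$ is upper semicontinuous. By the compactness of $\K_C$, the sets
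\[
O_{C,j}:=\{u\mid\phi(u+X)<1/j\text{ for all }X\in\K_C\}
\]
are open.

They are also dense. Let $u$ be given, and let $U$ be uniformly distributed on a small closed cube $B\subseteq\R^d$ centred at $0$. Divide $S$ into finitely many Borel sets of diameter at most $1/k$. Since $m$ is atomless, there is a Borel map $S\to B$ which has the law of $U$ conditionally on each piece of positive measure. By the theorems of Lusin and Tietze, it agrees with a continuous map $h_k:S\to B$ outside a set of measure at most $1/k$. Under $m$, the pair $(s,h_k(s))$ converges in law to $(s,U)$, with $U$ independent of $s$.

Suppose that no $u+h_k$ lies in $O_{C,j}$. Then there are $X_k\in\K_C$ with $\phi(u+h_k+X_k)\ge1/j$, and along a subsequence $X_k\to X$ uniformly. Along it, $u+h_k+X_k$ converges in law to $u(s)+X(s)+U$. This law is absolutely continuous and so gives no mass to the closed set $\Sigma$, which contradicts the portmanteau theorem. As $B$ was arbitrarily small, $O_{C,j}$ is dense.

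By Baire's theorem, $\bigcap_{C,j}O_{C,j}$ is a dense $G_\delta$. Let $u$ belong to it, let $\lambda\in(0,1)$, and choose $C\ge\|u\|_\infty/(1-\lambda)$. For $X\in\K_C$ put
\[
\sigma^X:=\nu(u+\lambda X),\qquad v^X:=e(u+\lambda X,\sigma^X).
\]
Then $\|v^X\|_\infty\le\|u\|_\infty+\lambda C\le C$, so $X\mapsto Pv^X$ maps $\K_C$ into itself. Since $\lambda X\in\K_C$, we have $u(s)+\lambda X(s)\notin\Sigma$ for a.e.\ $s$. By \eqref{eq:selection} and dominated convergence, $\sigma^X$ and $v^X$ depend continuously on $X$ in $L^1(m)$. Hence $X\mapsto Pv^X$ is continuous, and Schauder's theorem gives a fixed point $X$.

For this $X$ we have $v^X=e(u+\lambda Pv^X,\sigma^X)$. The payoff of the stationary profile $\sigma^X$ is the only bounded solution of this equation, so it equals $v^X$. Finally, $r(u+\lambda Pv^X,\sigma^X)=0$ at every state by \eqref{eq:selection}. So $\sigma^X$ is a Markov perfect equilibrium.
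\end{proof}

\begin{remark}
In this proof the set $\{\sigma^X\mid X\in\K_C\}$ is compact in $L^1(m)$. By Proposition \ref{prop:eder}\ref{it:aa}, all strategies obtained by backward induction with the selection $\nu$ therefore share one modulus of continuity, however long the horizon. For generic payoffs this selection never produces the behaviour shown in Figure \ref{fig:rad}.
\end{remark}

\end{document}
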